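\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Zl{{\Z_\ell}}
\def\Ql{{\Q_\ell}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\U{{\mathcal U}}
\def\fA{{\mathfrak A}}
\def\X{{\mathfrak X}}
\def\fa{{\mathfrak a}}
\def\fk{{\mathfrak k}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fu{{\mathfrak u}}
\def\Xbar{{\overline X}}
\def\Ybar{{\overline Y}}
\def\ubar{{\bar u}}
\def\hot{\mathbin{\widehat\otimes}}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Spec{\operatorname{Spec}}

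\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Unipotent Anabelian Geometry of Curves]{The Grothendieck Conjecture for Unipotent Fundamental Groups of Projective Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 14H30; Secondary 11G30, 14F35, 11R23}

\keywords{anabelian geometry, unipotent completion, Galois action, Alexander module}

\begin{abstract}
We show that a smooth projective curve of genus at least 2 over a finitely generated field of characteristic zero is determined by the outer Galois action on the $\Ql$-unipotent completion of its fundamental group, for any one prime $\ell$. More precisely, every Galois equivariant outer isomorphism of two such completions comes from a unique isomorphism of the curves. No integral structure is assumed, and the main task is to recover it from the Galois action. We do this by showing that an equivariant isomorphism, which is a priori only a formal power series at the trivial character, extends over the whole $\ell$-adic character variety.
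\end{abstract}

\maketitle

\section{Introduction}

Fix a prime number $\ell$ and a finitely generated extension $K$ of $\Q$ with absolute Galois group $G_K$. Curves will be smooth and geometrically connected. For a curve $X$ over $K$, denote the maximal pro-$\ell$ quotient of $\pi_1(X_{\overline K})$ by $\Delta_X$ and the corresponding quotient of $\pi_1(X)$ by $\Pi_X$. These form an extension
\begin{equation}
\label{eqn:ext}
1 \to \Delta_X \to \Pi_X \to G_K \to 1.
\end{equation}
The {\em unipotent fundamental group} $\U_X$ is the prounipotent $\Ql$-group of group-like elements of the complete Hopf algebra
$$
\varprojlim_m \big(\Zl[[\Delta_X]]/I^m\big)[1/\ell],
$$
where $I$ is the augmentation ideal. It is the $\ell$-adic realization of Deligne's motivic fundamental group \cite{deligne}. The extension (\ref{eqn:ext}) gives an outer action
$$
\rho_X : G_K \to \Out \U_X.
$$

The group $\U_X$ depends only on the topological type of $X$. In \cite{hain:turaev}, Hain shows that for an affine curve with a quasi-algebraic framing, Hodge theory identifies the completed group algebra and the Goldman--Turaev Lie bialgebra with their associated gradeds. What distinguishes one curve from another is the action of the Mumford--Tate group, or of the Galois group, on these fixed objects. It is natural to ask how much of the curve this action remembers.

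Hain points out that the mixed Hodge structure, {\em together with its integral lattice}, determines the smooth compactification of $X$, and $X$ itself up to finitely many choices. (See the introduction of \cite{hain:turaev}, and \cite{hain:geom}.) On the Galois side, Grothendieck's anabelian conjecture was proved by Tamagawa \cite{tamagawa} and Mochizuki \cite{mochizuki}, and Mochizuki showed that the extension (\ref{eqn:ext}) already determines a hyperbolic curve. The integral structure is essential to these arguments. It supplies the jacobian in the first case and the finite coverings of $X$ in the second. But $\U_X$ has no finite quotients, and a lattice is not part of the realization of a motive with rational coefficients. Our main result is that, in the $\ell$-adic realization, the lattice is not needed.

Call an isomorphism $\phi : \U_X \to \U_Y$ {\em equivariant} if $\phi\rho_X(g)\phi^{-1} = \rho_Y(g)$ in $\Out\U_Y$ for all $g\in G_K$. Denote the set of these, modulo inner automorphisms of $\U_Y$, by $\Isom_{G_K}^{\mathrm{out}}(\U_X,\U_Y)$.

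\begin{bigtheorem}
\label{thm:main}
If $X$ and $Y$ are projective curves of genus $\ge 2$ over $K$, then
$$
\Isom_K(X,Y) \to \Isom_{G_K}^{\mathrm{out}}(\U_X,\U_Y)
$$
is a bijection. In particular, every equivariant isomorphism $\U_X\to\U_Y$ carries $\Delta_X$ onto a conjugate of $\Delta_Y$.
\end{bigtheorem}

There is no hypothesis on $\ell$, on the reduction of the curves, or on their jacobians.

\begin{bigcorollary}
\label{cor:centralizer}
If $X$ is projective of genus $\ge 2$, the centralizer of $\rho_X(G_K)$ in $\Out\U_X$ is the finite group $\Aut_K X$. In particular, the automorphism $-1$ of $H_1(\U_X)$ lifts to an equivariant automorphism of $\U_X$ if and only if $X_{\overline K}$ is hyperelliptic.
\end{bigcorollary}

The first layers of $\U_X$ do not suffice for these results. The abelianization sees only the isogeny class of the jacobian. The first extension class in $\rho_X$ is the $\ell$-adic class of the Ceresa cycle \cite{hain-matsumoto}, which is torsion for some non-hyperelliptic curves \cite{blls}.

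For affine curves we obtain an $\ell$-adic counterpart of Hain's observation in which no lattice appears.

\begin{bigtheorem}
\label{thm:affine}
Suppose that $X$ and $Y$ are curves over $K$ whose smooth compactifications $\Xbar$ and $\Ybar$ have genus $\ge 2$. Every equivariant isomorphism $\U_X \to \U_Y$ descends to an isomorphism $\U_\Xbar \to \U_\Ybar$ whose outer class is induced by a unique isomorphism $f:\Xbar\to\Ybar$. Each puncture of $Y$ differs from the image of a puncture of $X$ by a torsion point of the jacobian. Consequently, $(\U_X,\rho_X)$ determines $\Xbar$, and leaves only finitely many possibilities for $X$.
\end{bigtheorem}

\begin{remark}
We do not prove that the punctures correspond exactly, and we do not treat genus $\le 1$ or the Hodge realization. Nor do we address the conjecture in \cite{hain:turaev} on the Kashiwara--Vergne group. Like the recently proved Deligne--Drinfeld conjecture \cite{openai,willwacher}, it concerns the size of the motivic group, whereas our results concern what its action determines.
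\end{remark}

The closest earlier result is Mochizuki's theorem, which is the pro-$\ell$ version of Theorem~\ref{thm:main} and which we use as the last step of the proof. Nakamura and Tsunogai \cite{nakamura-tsunogai} had bounded pro-$\ell$ Galois centralizers using weights. Hain and Matsumoto \cite{hain-matsumoto} characterized, in terms of the Ceresa class, when the Galois image in the unipotent setting is as large as possible, assuming that the image on $H_1$ is. We know of no earlier result of the form of Theorem~\ref{thm:main}.

Several of our tools are borrowed. Galois actions on pro-$\ell$ Alexander modules go back to Ihara \cite{ihara}, and their interpretation as sheaves on a space of characters to Gabber and Loeser \cite{gabber-loeser}. The use of Bogomolov's homotheties to study convergence in completed group algebras is due to Litt \cite{litt}. We also use the linearity theorem of Esnault and Kerz \cite{esnault-kerz}.

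Here is an outline of the proof. Filter the group algebra by the powers of the commutator ideal. The components of an equivariant isomorphism $\phi$ are then formal sections, at the trivial character, of coherent sheaves on powers of the character variety. These sheaves are built from the Alexander module $M$, whose fibers at torsion characters are summands of the homology of abelian coverings of $X$. The proof has three steps:
\begin{enumerate}
\item We compute the invariants of these sheaves under the kernel of the Galois action on $H_1(X)$. A congruence (Section~\ref{sec:lemmas}) shows that the weights of such invariants cannot jump in codimension 2. The weights of $M$ do jump, because near the trivial character $M$ is the cone over a null correlation bundle. This is exploited in Section~\ref{sec:invariants}.
\item We deduce that, after conjugation, each component of $\phi$ has bounded denominators (Section~\ref{sec:lattice}).
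\item Evaluating at torsion characters lifts $\phi$ to abelian coverings. Iterating gives an isomorphism $\Pi_X\cong\Pi_Y$, and Mochizuki's theorem applies (Section~\ref{sec:proof}).
\end{enumerate}
Theorem~\ref{thm:affine} is proved in Section~\ref{sec:affine}.

\section{Notation and Conventions}
\label{sec:notation}

Commutator subgroups and powers of ideals are always closed. We identify a prounipotent group with its group of $\Ql$-points. A superscript $\circ$ marks an integral object; omitting it means that $\ell$ has been inverted.

\subsection{Character varieties}

Suppose that $L$ is a finitely generated free $\Zl$-module with basis $t_1,\dots,t_r$. Write $[t]$ for $t\in L$ regarded as an element of the group ring. Set
$$
\Lambda_L^\circ = \Zl[[L]] = \Zl[[x_1,\dots,x_r]],\quad x_i = [t_i]-1,
$$
and $\X_L = \Spec\Lambda_L$. The ring $\Lambda_L$ is a regular factorial domain of dimension $r$. Its $\overline\Q_\ell$-points are the continuous characters of $L$. Those of finite order are the {\em torsion points}. We enlarge the coefficient field $\Ql$ to a finite extension, without comment, when we need a given torsion point to be defined over it.

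The completion of $\Lambda_L$ at a torsion point $\zeta$ is identified with the completed symmetric algebra of $L\otimes\Ql$ by $[t] = \zeta(t)e^t$. The fiber of a module $\cF$ at a point $\xi$ is denoted $\cF(\xi)$. Its completion is denoted $\widehat\cF$; this is taken at the trivial character unless another torsion point is specified. The binomial series $(1+x)^a$, where $a\in \Ql$, has bounded coefficients only when $a\in\Zl$. So for $v\in L\otimes\Ql$,
\begin{equation}
\label{eqn:exp}
e^v \in \Lambda_L \iff v\in L.
\end{equation}

A {\em coset} in $\X_L$ is the translate by a torsion point of a subgroup $\X_{L/L_0}$, where $L/L_0$ is torsion free. Torsion points are Zariski dense in it. Elements of $\Hom(L,\Ql)$ will be called {\em rational} tangent vectors. Each subspace of $\Hom(L,\Ql)$ is the tangent space of a unique coset through a given torsion point. We need the following case of the main linearity theorem of \cite[\S3]{esnault-kerz}.

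\begin{theorem}[Esnault--Kerz]
\label{thm:ek}
Let $\lambda>1$ be an integer prime to $\ell$. A Zariski closed subset of $\X_L(\overline\Q_\ell)$ that is mapped onto itself by $\chi\mapsto\chi^\lambda$ is a finite union of cosets.
\end{theorem}

\subsection{Invariants}

Suppose that a group $H$ acts linearly on a finitely generated module $\cF$ over a noetherian domain. The endomorphisms $h-1$ span a finitely generated module, so $\cF^H$ is the kernel of a map $\cF\to\cF^m$ and its formation commutes with flat base change. If $\cF$ is reflexive, then $\cF^H$ is reflexive and $\cF/\cF^H$ is torsion free.

\section{Preliminaries}

In this section $\Delta$ is the pro-$\ell$ completion of the fundamental group of a closed oriented surface of genus $g\ge 2$, with standard generators $a_i,b_i$. Let $N$ be its commutator subgroup. Set
$$
T = \Delta/N,\quad V = T\otimes\Ql,\quad \Lambda = \Lambda_T,\quad \X = \X_T.
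$$
Denote the inverse image of $\ell^nT$ in $\Delta$ by $\Delta_n$. Let $\U$ be the unipotent completion of $\Delta$ and $\fu$ its Lie algebra. It is well known that $\fu$ is isomorphic to the completion of the free Lie algebra on $V$ modulo $\omega = \sum[a_i,b_i]$; cf.\ \cite{labute}. The image in $V$ of $u\in\U$ is denoted $\ubar$.

\subsection{The Alexander module}

Set $A^\circ = \Zl[[\Delta]]$. Let $I^\circ$ be its augmentation ideal and $J^\circ$ the kernel of $A^\circ\to\Lambda^\circ$. Set
$$
\fA^\circ = I^\circ/J^\circ I^\circ \quad\text{and}\quad M^\circ = J^\circ/J^\circ I^\circ \cong N^{\mathrm{ab}}.
$$
The Fox calculus gives a complex
\begin{equation}
\label{eqn:fox}
\Lambda \overset{d_2}{\longrightarrow} \Lambda^{2g} \overset{d_1}{\longrightarrow} \Lambda
\end{equation}
that computes $H_\bullet(\Delta;\Lambda)$. The entries of $d_1$ are $[a_i]-1,[b_i]-1$, and those of $d_2$ are $1-[b_i],[a_i]-1$. The cokernel of $d_2$ is $\fA$, and there is an exact sequence
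\begin{equation}
\label{eqn:crowell}
0\to M\to \fA\to I_\Lambda\to 0,
\end{equation}
where $I_\Lambda$ is the augmentation ideal of $\Lambda$.

\begin{lemma}
\label{lem:alex}
Away from the trivial character, $M$ is locally free of rank $2g-2$ with fiber $H_1(\Delta;\xi)$ at $\xi$. At the trivial character it has depth $2$. So it is reflexive, and is not free there. If $L\supseteq T$ is a lattice in $V$, $v\in V$, and multiplication by $e^v$ preserves $M\otimes_\Lambda\Lambda_L\subset\widehat M$, then $v\in L$.
\end{lemma}

\begin{proof}
The complex (\ref{eqn:fox}) is locally split away from $1$. At $1$, the module $\fA$ has depth $2g-1\ge3$ and $I_\Lambda$ has depth $1$, so that $M$ has depth $2<2g$. The trace of an endomorphism of a finitely generated torsion free $\Lambda_L$-module lies in $\Lambda_L$, as this ring is normal. In the last assertion the trace is $(2g-2)e^v$. Now apply (\ref{eqn:exp}).
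\end{proof}

For $k\ge1$, write $\X^k = \X_{T^k}$. Let $p_1,\dots,p_k : \X^k\to\X$ be the projections and $p_0$ the product map. Set $Z_i = p_i^{-1}(1)$, and let $I_0$ be the ideal of $Z_0$. Define
$$
P_k = (M^\circ)^{\hot k}[1/\ell] = p_1^\ast M\otimes\dots\otimes p_k^\ast M
\quad\text{and}\quad
C_k = \widehat P_k/P_k.
$$
We regard these as $\Lambda$-modules via $p_0$, that is, via the diagonal action of $T$.

\begin{lemma}
\label{lem:depth}
The module $P_k$ is reflexive. The local cohomology $H^0_\fa(C_k)$ vanishes for every ideal $\fa$ of $\Lambda_{T^k}$ of height $\ge2$. If $k\ge2$, then $H^1_{I_0}(C_k)=0$.
\end{lemma}

\begin{proof}
A torsion free compact $\Zl$-module is a product of copies of $\Zl$. So $p_2^\ast M\otimes\dots\otimes p_k^\ast M$ is flat over the first factor and, by induction, the tensor product defining $P_k$ has no higher Tor. If a prime $\fq$ of height $h$ lies in exactly $j$ of $Z_1,\dots,Z_k$, then $(P_k)_\fq$ therefore has projective dimension $\le j(2g-2)$ and depth $\ge h-j(2g-2)$. Since $h\ge 2gj$, it is either free or of depth $\ge2$. Thus $P_k$ is reflexive.

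Suppose that $k\ge2$ and that $\fq$ also lies in $Z_0$. If $j<k$, then $h\ge2g(j+1)$ and the depth is $\ge2g$. If $j=k$, it is $\ge2k$. So $H^i_{I_0}(P_k)=0$ for $i\le3$. Since local cohomology commutes with flat base change, $H^i_\fa(C_k)$ vanishes whenever $H^i_\fa(P_k)$ and $H^{i+1}_\fa(P_k)$ do.
\end{proof}

\subsection{Bounded elements}

Let $\widehat A = \varprojlim (A^\circ/(I^\circ)^m)[1/\ell]$ be the completed enveloping algebra of $\fu$, and let $\widehat J$ be the kernel of $\widehat A\to\widehat\Lambda$. The Fox calculus in $\widehat A$ identifies the abelianization of $[\fu,\fu]$ with $\widehat M$. Conjugation by $u\in\U$ acts on it as multiplication by $e^\ubar$.

The pro-$\ell$ group $N$ is free, as $H^2(N,\F_\ell) = \varinjlim H^2(\Delta_n,\F_\ell)=0$. The Lie algebra $[\fu,\fu]$ is also free. Indeed, by elimination, the kernel of the functional on $\fu$ dual to $a_1$ is free, and subalgebras of free Lie algebras are free. It follows that multiplication induces isomorphisms
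\begin{equation}
\label{eqn:gr}
(M^\circ)^{\hot k}\hot\Lambda^\circ \cong (J^\circ)^k/(J^\circ)^{k+1}
\quad\text{and}\quad
\widehat P_k\hot\widehat\Lambda \cong \widehat J^k/\widehat J^{k+1}.
\end{equation}
The first of these groups injects into the second, since $P_k$ is torsion free. Hence
$$
A_k := \big(A^\circ/(J^\circ)^{k+1}\big)[1/\ell] \quad\text{is a subalgebra of}\quad \widehat A_k := \widehat A/\widehat J^{k+1},
$$
and the inclusion is strict for the $J$-adic filtrations. One should think of $A_k$ as the elements with bounded denominators.

Let $B_k$ be the set of $u\in\U$ whose image in $\widehat A_k$ lies in $A_k$. By (\ref{eqn:exp}), such a $u$ has $\ubar\in T$, and so is invertible in $A_k$. Thus $B_k$ is a group. It contains $\Delta$ and all rational powers of elements of $N$.

Denote the lower central series of $[\U,\U]$ by $\U^{(1)}\supset\U^{(2)}\supset\cdots$. The quotient $\U^{(j)}/\U^{(j+1)}$ is the space of Lie elements of $\widehat P_j$. This is the image of the iterated bracket $\theta_j \in \Z[S_j]$, which acts on it as multiplication by $j$.

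\begin{lemma}
\label{lem:B}
\begin{enumerate}
\item Modulo $\U^{(k+1)}$, the group $B_k$ is generated by $\Delta$ and the rational powers of elements of $N$. In particular, $B_{k-1} = \U^{(k)}B_k$.
\item If $k\ge1$ and conjugation by $u\in\U$ preserves $A_k$, then $u\in B_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Lie element of $\widehat P_j$ that lies in $P_j$ is a rational multiple of an element of $\theta_j((M^\circ)^{\hot j})$. It is therefore the class of a rational power of an element of the $j$th term of the lower central series of $N$. If $u\in B_k\cap\U^{(j)}$ with $j\le k$, then its class lies in $P_j$ by (\ref{eqn:gr}). The first assertion follows by induction on $j$.

In the second, conjugation by $u$ preserves $M$. So $\ubar\in T$ by Lemma~\ref{lem:alex}, and we may assume that $u\in\U^{(1)}$. Suppose that $u\in\U^{(j)}$, where $j\le k$, and let $z\in\widehat P_j$ be its class. The commutator of $u$ with each $\gamma\in\Delta$ lies in $B_k$, so that $(\gamma-1)z\in P_j$. Since $H^0_{I_0}(C_j)=0$, we have $z\in P_j$. So we can multiply $u$ by an element of $B_k$ to move it into $\U^{(j+1)}$.
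\end{proof}

\subsection{Homotheties and weights}
\label{sec:weights}

Suppose that a group $G$ acts on $\Delta$ by continuous automorphisms. Denote the kernel of its action on $V$ by $G_\infty$. Call $\tau\in G$ an {\em $n$-homothety} if it acts on $\Delta_n^{\mathrm{ab}}$ as a scalar $\lambda(\tau)\in1+\ell^n\Zl$. It then acts on $V$ as the same scalar. Until the end of Section~\ref{sec:invariants} we assume:
\begin{itemize}
\item[(H)] For each $n\ge1$, the multipliers $\lambda(\tau)$ of the $n$-homotheties form an open subgroup of $\Z_\ell^\times$.
\end{itemize}
This condition passes to subgroups of finite index. When $G$ acts on two surface groups, we require an $n$-homothety to act as the same scalar for both.

Let $D$ be a coset in $\X_L$, where $L$ is a lattice in $V^k$. For large $n$, the elements of $G$ that act on $V$ as scalars in $1+\ell^n\Zl$ act on $D$. An {\em equivariant module} on $D$ is a finitely generated module with a semilinear action of this subgroup, for some $n$, that preserves a finitely generated integral model. The group $G_\infty$ acts linearly on it.

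\begin{definition}
An equivariant module $\cF$ is {\em pure of weight $w$} at a torsion point $\xi$ if it is free near $\xi$ and if, for all sufficiently large $n$ and all $n$-homotheties $\tau$, the operator $\lambda(\tau)^{-w}\tau$ has finite order on $\cF(\xi)$.
\end{definition}

Our weights are the negatives of those of Hodge theory. If $\xi\neq1$ has order dividing $\ell^n$, then $M(\xi)=H_1(\Delta;\xi)$ is a quotient of $\Delta_n^{\mathrm{ab}}\otimes\Ql(\xi)$. So $M$ is pure of weight $1$ at every non-trivial torsion point.

The trivial character is different. Let $\sigma\in G$ act on $V$ as a scalar $\lambda$ of infinite order. It acts on the $j$th graded quotient of $\widehat\fA$ as $\lambda^{j+1}$. So $\widehat\fA$ and $\widehat M$ are the products of their eigenspaces. We call the $\lambda^j$-eigenspace the part of {\em weight} $j$. Taking initial terms in (\ref{eqn:fox}) identifies $\widehat M$ with the completion of the homology of
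$$
\operatorname{Sym}V \overset{\omega}{\longrightarrow} \operatorname{Sym}V\otimes V \longrightarrow \operatorname{Sym}V.
$$
Use $\omega$ to identify $V$ with the tangent space $V^\ast$ of $\X$. The fiber of this graded module at $v\neq0$ is then $v^\perp/v$. These spaces form a vector bundle $\cE$ on the space $\P(V^\ast)$ of lines in $V^\ast$, the {\em null correlation bundle}. An element of $\widehat M$ of weight $j$ gives a section of $\cE(j-1)$.

If $W\subset V^\ast$ is an isotropic plane, then the restriction of $\cE$ to the line $\P(W)$ has the filtration
\begin{equation}
\label{eqn:jump}
W/v\ \subseteq\ W^\perp/v\ \subset\ v^\perp/v
\end{equation}
whose graded quotients are $\cO(1)$, $\cO^{2g-4}$ and $\cO(-1)$. Consequently, {\em every section of $\cE|_{\P(W)}$ lies in $W^\perp/v$, and every endomorphism of it preserves $W/v$}.

\section{Two Lemmas on Character Varieties}
\label{sec:lemmas}

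In this section $\lambda\in1+\ell\Zl$ has infinite order and $\sigma$ acts on $\Lambda_L$ by $[t]\mapsto[\lambda t]$.

\subsection{Weights do not jump in codimension 2}

Suppose that $\sigma$ acts semilinearly on a $\Lambda_L$-module $\cA$. Say that $\sigma$ is {\em finite} at a torsion point $\xi$ if some positive power of it fixes $\xi$ and acts trivially on $\cA(\xi)$.

\begin{lemma}
\label{lem:key}
Suppose that $\cA$ is projective and that $\sigma$ acts as an automorphism of a finitely generated integral model $\cA^\circ\subset\cA$. Let $Z\subset\X_L$ be a closed subset that has codimension $\ge2$ at the torsion point $\zeta$. If $\sigma$ is finite at all torsion points outside $Z$, then it is finite at $\zeta$.
\end{lemma}

\begin{proof}
We are free to replace $\sigma$ by a power, so we may translate and assume that $\zeta=1$. We may also assume that $1\in Z$. A general rational plane meets the tangent cone of $Z$ only at the origin. Restricting to the corresponding coset, we may assume that $L$ has rank $2$ and that $1$ is an isolated point of $Z$. Choose $h\in\Lambda_L^\circ$ that vanishes on $Z-\{1\}$ and not at $1$.

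Let $\fm$ be the maximal ideal of $\Lambda_L^\circ$. We may assume that $\sigma$ acts trivially on the finite group $\cA^\circ/\fm\cA^\circ$. It also acts trivially on $\fm/\fm^2$. So $\sigma-1$ maps $\fm^j\cA^\circ$ into $\fm^{j+1}\cA^\circ$. Since $\sigma^{\ell^n}-1\equiv(\sigma-1)^{\ell^n} \bmod \ell$,
$$
(\sigma^{\ell^n}-1)\cA^\circ \subseteq (\ell,\fm^{\ell^n})\cA^\circ.
$$
Take $n$ so that $\ell^n$ exceeds the ramification index of the coefficient field. If $\xi$ is a character of $L/\ell^nL$, then $\sigma^{\ell^n}$ fixes $\xi$ and $\xi(\fm^{\ell^n})\subseteq\ell\overline\Z_\ell$. Thus $\sigma^{\ell^n}$ is congruent to $1$ mod $\ell$ on a lattice in $\cA(\xi)$. If $\xi\notin Z$, it also has finite order. The only roots of unity that can be congruent to $1$ mod $\ell$ are $\pm1$, so $\sigma^{2\ell^n}$ acts trivially on $\cA(\xi)$.

Let $a\in\cA^\circ$ and let $\psi:\cA^\circ\to\Lambda_L^\circ$ be linear. The function
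$$
F_n = h\,\psi\big((\sigma^{2\ell^n}-1)a\big)\in\Lambda_L^\circ
$$
vanishes at all non-trivial characters of $L/\ell^nL$. The sum of the values of an element of $\Lambda^\circ_L$ at all characters of this group is divisible by its order. So $F_n(1)$ is divisible by $\ell^{2n}$. As $\cA$ is projective, the functionals $\psi$ span the dual of $\cA(1)$. The automorphism $\sigma_1$ of $\cA(1)$ induced by $\sigma$ therefore satisfies $\sigma_1^{2\ell^n}-1 = O(\ell^{2n})$. Hence
$$
\log\sigma_1^2 = \lim_{n\to\infty}\ell^{-n}\big(\sigma_1^{2\ell^n}-1\big) = 0,
$$
and $\sigma_1$ has finite order.
\end{proof}

\begin{corollary}
\label{cor:key}
Let $\cF$ be a reflexive equivariant module on a coset $D$, and $\zeta\in D$ a torsion point. Suppose that $\cF$ is pure of weight $w$ at all torsion points outside a closed subset that has codimension $\ge2$ at $\zeta$, and that $\cA = \cF^{G_\infty}$ is projective. If $\sigma\in G$ acts on $V$ as a scalar $\lambda$ of infinite order and sufficiently close to $1$, then the action of $\lambda^{-w}\sigma$ on $\cA$ is finite at $\zeta$.
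\end{corollary}

\begin{proof}
The torsion free module $\cF/\cA$ is locally free in codimension $1$. So, after enlarging the closed subset, $\cA(\xi)$ injects into $\cF(\xi)$ at every torsion point $\xi$ outside it. Given such a $\xi$ and a large $n$, (H) provides an $n$-homothety $\tau$ with $\lambda(\tau)=\lambda^m$ for some $m>0$. Since $\tau^{-1}\sigma^m\in G_\infty$, the elements $\sigma^m$ and $\tau$ act in the same way on $\cA$. So $\lambda^{-w}\sigma$ is finite at $\xi$, and the lemma applies.
\end{proof}

Since $\cA$ is reflexive, it is automatically projective if $\dim D=2$ or if $\cA$ has rank $1$.

\subsection{A criterion for bounded denominators}

The last step of the following proof is a variant of the Dieudonn\'e--Dwork lemma. Here the coefficient field is $\Ql$.

\begin{lemma}
\label{lem:rank1}
Let $f\in\widehat\Lambda_L$ have constant term $1$, and set $c_m=\sigma^m(f)/f$. Suppose that $c_1\in\Lambda_L^\circ$ and that, for each torsion point $\xi$, there is an $m>0$ such that $\sigma^m$ fixes $\xi$ and $c_m(\xi)=1$. Then $f\in e^v(\Lambda_L^\circ)^\times$ for some $v\in L\otimes\Ql$.
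\end{lemma}

\begin{proof}
Let $\varphi$ be the endomorphism $[t]\mapsto[\ell t]$. For a series $c$ with constant term $1$, set
$$
\cL(c) = \ell^{-1}\log\big(c^\ell/\varphi(c)\big).
$$
If $c\in\Lambda_L^\circ$, then $c^\ell\equiv\varphi(c)\bmod\ell$, so that $\cL(c)\in\Lambda_L^\circ$.

Fix $n$. If $m$ satisfies the hypothesis for $\xi$, so do its multiples. So one $m$ serves for all characters of $L/\ell^nL$. Then
$$
(1+\sigma+\dots+\sigma^{m-1})\cL(c_1) = \cL(c_m)
$$
vanishes at all of these characters, and thus in $\Zl[L/\ell^nL]$. The $\sigma$-coinvariants of this permutation module are torsion free, so the image of $\cL(c_1)$ in them is zero. By compactness, $\cL(c_1)=(\sigma-1)\nu$ for some $\nu\in\Lambda_L^\circ$. The series $\cL(f)-\nu$ is fixed by $\sigma$, and so is constant. Since $\cL(f)$ has no constant term, $\cL(f)\in\Lambda_L^\circ$.

As $\cL(e^v)=0$, we may assume that $f$ has no linear term. Suppose that the coefficients of $f$ in $x_1,\dots,x_r$ are integral in degrees $<d$, where $d\ge2$. Write $f=f_0(1+f_d+\cdots)$, where $f_0$ is the truncation of $f$ and $f_d$ is homogeneous of degree $d$. Then
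$$
\cL(f)-\cL(f_0) = (1-\ell^{d-1})f_d + \text{ higher order terms},
$$
which shows that $f_d$ is integral.
\end{proof}

\section{Galois Invariants of Alexander Modules}
\label{sec:invariants}

We now apply Corollary~\ref{cor:key} to $2$-dimensional cosets that are tangent to isotropic planes.

\begin{proposition}
\label{prop:schur}
The module $\End(\widehat M)^{G_\infty}$ has rank $1$.
\end{proposition}

\begin{proof}
Grade $\widehat M$ by an element $\sigma$ as in Section~\ref{sec:weights}. Since $\sigma$ normalizes $G_\infty$, the invariants form a graded submodule. Let $s$ be a homogeneous invariant. It has a value $s(v)\in\End(v^\perp/v)$ at each $v\neq0$.

Let $W$ be a rational isotropic plane and $S$ the coset through $1$ tangent to it. The module $\cF=(\End(M)|_S)^{\vee\vee}$ is pure of weight $0$ at all non-trivial torsion points. By Corollary~\ref{cor:key}, $\widehat\cF^{G_\infty}$ is generated by elements of weight $0$. These are endomorphisms of $\cE|_{\P(W)}$. The image of $s$ in $\widehat\cF$ is a combination of them with polynomial coefficients. So, by (\ref{eqn:jump}), $s(v)$ preserves $W/v$ for all non-zero $v\in W$.

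If $v$ is rational, every rational line in $v^\perp/v$ has the form $W/v$. So $s(v)$ is a scalar. Since rational vectors are Zariski dense, $s$ is generically scalar.
\end{proof}

\begin{proposition}
\label{prop:no_invariants}
Let $D\subseteq\X^k$ be a coset for which $p_1:D\to\X$ is surjective on tangent spaces, and let $\zeta\in D$ be a torsion point with $p_1(\zeta)=1$. Let $\cF$ be an equivariant module on $D$ that is pure of weight $w$ at all torsion points of a Zariski neighbourhood of $\zeta$. Then the generic fiber of $\cH = p_1^\ast M\otimes\cF$ on $D$ has no non-zero $G_\infty$-invariants.
\end{proposition}

\begin{proof}
In this proof, completions are taken at $\zeta$. Choose $\sigma\in G$ that fixes $\zeta$, acts on $V$ as a scalar $\lambda$ of infinite order, and acts on $F=\cF(\zeta)$ as $\lambda^w$. It grades $\widehat\cH$ and identifies $\widehat\cF$ with the free module on $F$. As $p_1$ is smooth at $\zeta$, the module $\widehat\cH$ is torsion free. So it suffices to show that each homogeneous $s\in\widehat\cH^{G_\infty}$ vanishes. Write $v_1$ for the image in $V^\ast$ of a tangent vector $v$ of $D$. When $v_1\neq0$, the element $s$ has a value $s(v)\in(v_1^\perp/v_1)\otimes F$.

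Suppose that $v$ is rational. Given a rational vector $y_1\in v_1^\perp$ that is not a multiple of $v_1$, lift it to a rational tangent vector $y$ of $D$. Let $S$ be the coset through $\zeta$ tangent to the span of $v$ and $y$. This plane maps isomorphically onto an isotropic plane $W\subset V^\ast$. So $\zeta$ is isolated in $S\cap Z_1$, and $(\cH|_S)^{\vee\vee}$ is pure of weight $w+1$ at all torsion points of a punctured neighbourhood of $\zeta$. By Corollary~\ref{cor:key}, the invariants in its completion are generated by elements of weight $w+1$. These are sections of $\cE|_{\P(W)}\otimes F$. By (\ref{eqn:jump}),
$$
s(v)\in (W^\perp/v_1)\otimes F.
$$
Thus $s(v)$ is orthogonal to $y_1$. Since $y_1$ was arbitrary and the form on $v_1^\perp/v_1$ is non-degenerate, $s(v)=0$. By Zariski density, $s=0$.
\end{proof}

The obstructions that arise in the next section lie in the $\Lambda_{T^k}$-module
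$$
H_k := \Hom_\Lambda(\fA,C_k)/C_k,
$$
where $z\in C_k$ is sent to the homomorphism $\gamma-1\mapsto(\gamma-1)z$. The group $G$ acts on it semilinearly.

\begin{corollary}
\label{cor:H1}
If $k\ge2$, then $H_k^G=0$.
\end{corollary}

\begin{proof}
Set $R=\Lambda_{T^k}$. Since $H_k$ is a submodule of $C_k^{2g}/C_k$ and $H^0_{I_0}(C_k)=H^1_{I_0}(C_k)=0$, no associated prime of $H_k$ contains $I_0$. Away from $Z_0$, the pullback of (\ref{eqn:crowell}) along $p_0$ is a locally split sequence of locally free modules, so that there $H_k = p_0^\ast M^\vee\otimes C_k$. By Lemma~\ref{lem:depth}, every associated prime of $H_k$ has height $\le1$.

Suppose that $o\in H_k^G$ is non-zero. Let $\fp$ be a minimal prime of its annihilator. Then $\fp$ has height $\le1$, is fixed by a finite index subgroup of $G$, and $o$ has non-zero image in
$$
(H_k)_\fp = \cN_\fp\otimes_R(\widehat R/R),\quad\text{where } \cN = p_0^\ast M^\vee\otimes P_k.
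$$
The module $\cN_\fp$ is free, and $G_\infty$ acts trivially on $\widehat R/R$. We claim that the fiber $\cN(\fp)$ has no non-zero $G_\infty$-invariants. If so, there are $g_1,\dots,g_m\in G_\infty$ for which $(g_i-1)_i:\cN_\fp\to\cN_\fp^m$ is injective on fibers, and therefore split injective. This contradicts the invariance of $o$.

To prove the claim, let $D$ be a geometric component of the zero locus of $\fp$. By (H) and Theorem~\ref{thm:ek}, either $D=\X^k$ or
$$
D=\{\chi_1(t_1)\cdots\chi_k(t_k)=\eta\},
$$
where $\eta$ is a root of unity and $t_1,\dots,t_k\in T$ are not all zero. As $k\ge2$, we may reorder the factors so that $t_2\neq0$. In both cases, $p_1:D\to\X$ is surjective on tangent spaces and $D\cap Z_1$ is a non-empty union of cosets of codimension $\le1$ in $Z_1$. Each of $Z_0,Z_2,\dots,Z_k$ meets $Z_1$ in codimension $2g$. So $D\cap Z_1$ has a torsion point $\zeta$ that lies in none of them. Now apply Proposition~\ref{prop:no_invariants} to the restriction of $p_0^\ast M^\vee\otimes p_2^\ast M\otimes\dots\otimes p_k^\ast M$ to $D$.
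\end{proof}

\section{Recovering the Lattice}
\label{sec:lattice}

In order to pass to coverings, we allow groups slightly more general than $G_K$.

\begin{definition}
An {\em arithmetic pair} over a profinite group $Q$ consists of two extensions of profinite groups
$$
1\to\Delta_X\to\Pi_X\to Q\to1 \quad\text{and}\quad 1\to\Delta_Y\to\Pi_Y\to Q\to1
$$
with the following property. Some open subgroup of $Q$ can be identified with the absolute Galois group of a finitely generated extension of $\Q$ in such a way that the restrictions of the two extensions to it are the extensions (\ref{eqn:ext}) of two projective curves of genus $\ge2$ over that field.
\end{definition}

Fix an arithmetic pair. The group $G=\Pi_X\times_Q\Pi_Y$ acts on $\Delta_X$ and $\Delta_Y$ by conjugation.

\begin{lemma}
The action of $G$ on the pair $\Delta_X,\Delta_Y$ satisfies {\rm(H)}.
\end{lemma}

\begin{proof}
Over a finite extension $K'$ of the field in the definition, both curves have rational points. These embed $G_{K'}$ in $G$. It acts on $\Delta_{X,n}^{\mathrm{ab}}\oplus\Delta_{Y,n}^{\mathrm{ab}}$ as on the Tate module of a product of two jacobians over $K'$. Bogomolov's theorem \cite{bogomolov} states that the image of the Galois group of a number field in the automorphism group of the $\ell$-adic Tate module of an abelian variety contains an open subgroup of the scalars. The same follows for $K'$ by spreading out and restricting to the decomposition group of a closed point.
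\end{proof}

Let $\phi:\U_X\to\U_Y$ be an isomorphism that is equivariant for the outer actions of $Q$. Use it to identify $V_X$ and $V_Y$ with one $G$-module $V$. For each $g\in G$ there is a $u_g\in\U_Y$ with
\begin{equation}
\label{eqn:u}
\phi\circ g = \Ad(u_g)\circ g\circ\phi.
\end{equation}
The adjoint map $V\to\Hom(V,\Lambda^2V/\omega)$ is injective. So $\ubar_g$ is determined by the actions on the $2$-step nilpotent quotients, and $g\mapsto\ubar_g$ is a continuous cocycle $G\to V$.

\subsection{The metabelian quotient}

\begin{proposition}
\label{prop:lattice}
The lattices $T_X$ and $T_Y$ in $V$ are equal. After composing $\phi$ with an inner automorphism, the induced isomorphism $\Phi:\widehat M_X\to\widehat M_Y$ carries $M_X$ onto $M_Y$.
\end{proposition}

\begin{proof}
Set $L=T_X+T_Y$ and $R=\Lambda_L$. This ring is finite and free over $\Lambda_{T_X}$ and $\Lambda_{T_Y}$, and all three rings have the same completion. Let $M'_X$ and $M'_Y$ be the extensions of $M_X$ and $M_Y$ to $R$. For this proof, replace $G$ by the open subgroup on which $\ubar_g\in L$. Let $g\in G$ act on $M_Y'$ as $[\ubar_g]\,g$. The reflexive equivariant module
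$$
\cF=\Hom_R(M'_X,M'_Y)
$$
is pure of weight $0$ at all but finitely many torsion points, as the twist by $[\ubar_g]$ changes the action on such a fiber only by roots of unity. By (\ref{eqn:u}), $\Phi\in\widehat\cF$ is fixed by $G$.

Since $\Phi$ is an isomorphism, Proposition~\ref{prop:schur} implies that $\cF^{G_\infty}$ has rank $1$. Being reflexive, it is free. Let $\epsilon$ be a generator. Then $\Phi=f\epsilon$ with $f\in\widehat R$. As $\Phi$ is surjective, $f$ is a unit, and we normalize $\epsilon$ so that $f$ has constant term $1$.

Choose $\sigma\in G$ that acts on $V$ as a scalar of infinite order close to $1$. Then
$$
\sigma^m(\epsilon) = c_m^{-1}\epsilon,\quad\text{where } c_m=\sigma^m(f)/f.
$$
So $c_1$ is a unit of $R$ with constant term $1$, which forces $c_1\in R^\circ$. By Corollary~\ref{cor:key}, the action of $\sigma$ on $R\epsilon$ is finite at {\em every} torsion point. Lemma~\ref{lem:rank1} now gives $v\in V$ such that $e^{-v}\Phi$ maps $M_X'$ into $M_Y'$.

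By symmetry, $e^{-v'}\Phi^{-1}$ maps $M_Y'$ into $M_X'$ for some $v'\in V$. Then $e^{-v-v'}$ preserves $M_X'$, and so is a unit of $R$ by Lemma~\ref{lem:alex}. Thus $e^{-v}\Phi$ is an isomorphism $M_X'\to M_Y'$. The locus where $M'_X$ is not free consists of the characters of $L/T_X$, and similarly for $Y$. So $T_X=T_Y=L$. Finally, $e^{-v}$ is induced by an inner automorphism.
\end{proof}

\subsection{The higher terms}

We also write $\phi$ for the induced isomorphisms $\widehat A_k^X\to\widehat A_k^Y$.

\begin{proposition}
\label{prop:bounded}
After composing $\phi$ with an inner automorphism, $\phi(A_k^X)=A_k^Y$ for all $k\ge0$.
\end{proposition}

\begin{proof}
Normalize $\phi$ as in Proposition~\ref{prop:lattice}. This gives the case $k=0$. By (\ref{eqn:gr}), $\phi$ then matches the $J$-adic graded quotients of $A_k^X$ and $A_k^Y$ for all $k$. We use it to identify the modules $P_k$ and $C_k$ of $X$ with those of $Y$.

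Suppose that $k\ge1$ and that $\phi(A^X_{k-1})=A^Y_{k-1}$. We will obtain the next case by conjugating by an element of $\U_Y^{(k)}$. This affects neither $\Phi$ nor the earlier cases, and the product of these elements converges.

For $a\in A_X^\circ$ we have
$$
\phi(a)\in A_k^Y+\widehat J^k/\widehat J^{k+1}.
$$
Take the second component and apply the augmentation $\varepsilon$ to the factor $\widehat\Lambda$ in (\ref{eqn:gr}). This gives a well-defined map $\delta:A_X^\circ\to C_k$ that satisfies
$$
\delta(ab)=a\,\delta(b)+\delta(a)\varepsilon(b).
$$
Its restriction to $I^\circ$ therefore induces a $\Lambda$-linear map $\delta:\fA_X\to C_k$. For $\gamma\in\Delta_X$, Lemma~\ref{lem:B} allows us to write $\phi(\gamma)=z_\gamma b_\gamma$ with $z_\gamma\in\U_Y^{(k)}$ and $b_\gamma\in B_k^Y$. Then $\delta(\gamma)$ is the class of $z_\gamma$.

We claim that the class of $\delta$ in $H_k$ vanishes. If $k=1$, then $\delta$ vanishes on $M_X$, and so factors through $I_\Lambda$. It extends to $\Lambda$ because $\Ext^1_\Lambda(\Lambda/I_\Lambda,C_1)=0$, which holds as $M\to\widehat M$ induces an isomorphism on all $\Ext^i_\Lambda(\Lambda/I_\Lambda,-)$.

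Suppose that $k\ge2$ and $g\in G$. By (\ref{eqn:u}), conjugation by $u_g$ preserves $A^Y_{k-1}$. By Lemma~\ref{lem:B}, $u_g=zb$ with $z\in\U_Y^{(k)}$ and $b\in B_k^Y$. Substituting this into $\phi(g\gamma)=u_g\,g(z_\gamma b_\gamma)\,u_g^{-1}$ gives
$$
\delta(g\gamma) = [\ubar_g]\,g\,\delta(\gamma)+(1-g\gamma)z.
$$
The operator $[\ubar_g]\,g$ on $C_k^Y$ corresponds to the natural action of $g$ on $C_k^X$. So the class of $\delta$ lies in $H_k^G$, which vanishes by Corollary~\ref{cor:H1}. This proves the claim.

Thus $\delta(\gamma)=(\gamma-1)z$ for some $z\in\widehat P_k$. Applying $\theta_k/k$, we may assume that $z$ is a Lie element. After conjugating by a lift of $z$ to $\U_Y^{(k)}$, we have $\phi(\Delta_X)\subseteq B_k^Y$. The images of the $2g$ generators of $\Delta_X$ then lie, for some $m$, in the subring
$$
\sum_{j=0}^k \ell^{-mj}(J_Y^\circ)^j
$$
of $A_k^Y$. This subring is compact, and hence closed in $\widehat A_k^Y$ for the inverse limit of the $\ell$-adic topologies. So it contains $\phi(A_X^\circ)$, and $\phi(A_k^X)\subseteq A_k^Y$. Equality holds as it holds on the graded quotients.
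\end{proof}

\subsection{Lifting to coverings}

Denote the unipotent completion of $\Delta_{X,n}$ by $\U_{X,n}$, and similarly for $Y$.

\begin{proposition}
\label{prop:lift}
For each $n\ge1$ there is an isomorphism
$$
\Pi_X/\Delta_{X,n}\cong\Pi_Y/\Delta_{Y,n}
$$
over $Q$ that agrees with $\phi$ on $T/\ell^nT$ and has the following property. If $Q_n$ denotes the common quotient, then $\Pi_X$ and $\Pi_Y$ form an arithmetic pair over $Q_n$, and there is an isomorphism $\U_{X,n}\to\U_{Y,n}$ that is equivariant for the outer actions of $Q_n$.
\end{proposition}

\begin{proof}
Normalize $\phi$ as in Proposition~\ref{prop:bounded}. By (\ref{eqn:u}) and Lemma~\ref{lem:B}, $u_g\in B_k^Y$ for all $k$ and all $g\in G$. In particular, $\ubar_g\in T$. For $g=(\gamma,\gamma')\in\Delta_X\times\Delta_Y$ we have $\ubar_g=\bar\gamma-\bar\gamma'$. It follows that the closed subgroup $\{g:\ubar_g=0\}$ of $G$ surjects onto $\Pi_X$ and $\Pi_Y$, and is the inverse image of the graph of an isomorphism $\Pi_X/N_X\to\Pi_Y/N_Y$ over $Q$ that is the identity on $T$. Dividing by $\ell^nT$ gives the first isomorphism.

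Choose a small open subgroup of $Q_n$ that meets the finite group $T/\ell^nT$ trivially. It is the Galois group of a finitely generated field, and its inverse images in $\Pi_X$ and $\Pi_Y$ belong to finite \'etale coverings of the two curves with that field of constants. So we have an arithmetic pair over $Q_n$.

Let $\mathfrak I$ be the kernel of $A_k\to\Ql[T/\ell^nT]$. The finite dimensional algebra $A_k/\mathfrak I^{k+1}$ contains the quotient of $\Zl[[\Delta_n]][1/\ell]$ by the $(k+1)$st power of its augmentation ideal. So the Zariski closure of $\Delta_n$ in it is the $k$-step nilpotent quotient $\U_{n,k}$ of $\U_n$. By Lemma~\ref{lem:B}(1), every $u\in B_k$ with $\ubar\in\ell^nT$ maps into $\U_{n,k}$.

Now $\phi$ induces algebra isomorphisms $A^X_k/\mathfrak I^{k+1}\to A^Y_k/\mathfrak I^{k+1}$. They carry $\Delta_{X,n}$, and hence its Zariski closure, into $\U_{Y,n,k}$. The same applies to $\phi^{-1}$. In the limit we obtain an isomorphism $\U_{X,n}\to\U_{Y,n}$. If $g\in\Pi_X\times_{Q_n}\Pi_Y$, then $\ubar_g\in\ell^nT$, so that $u_g$ defines an element of $\U_{Y,n}$. The identity (\ref{eqn:u}) holds on $A_k^X$ and descends to its quotient. This is the required equivariance.
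\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We use the following special case of \cite[Thm.~A]{mochizuki}. It applies because a finitely generated extension of $\Q$ embeds in a finitely generated extension of $\Ql$.

\begin{theorem}[Mochizuki]
\label{thm:mochizuki}
If $X$ and $Y$ are hyperbolic curves over $K$, then every isomorphism $\Pi_X\to\Pi_Y$ over $G_K$ is, up to conjugation by $\Delta_Y$, induced by a $K$-isomorphism $X\to Y$.
\end{theorem}

The map in Theorem~\ref{thm:main} is injective, since the automorphism group of a curve of genus $\ge2$ acts faithfully on its first homology.

Let $\phi:\U_X\to\U_Y$ be equivariant. By Proposition~\ref{prop:lattice}, it induces an isomorphism $T_X\to T_Y$. Fix $n$. Apply Proposition~\ref{prop:lift} with this $n$, and then apply it repeatedly, with $n=1$, to its own output. This produces compatible isomorphisms
$$
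\Pi_X/\Delta_X^{[j]}\cong\Pi_Y/\Delta_Y^{[j]},\qquad j\ge0,
$$
over $G_K$, where $\Delta^{[j]}$ is the $j$th iterated Frattini subgroup of $\Delta_n$. These subgroups have trivial intersection. In the limit we get an isomorphism $\Pi_X\to\Pi_Y$ over $G_K$. By Theorem~\ref{thm:mochizuki}, there is an isomorphism $f_n:X\to Y$ that agrees with $\phi$ on $T_X/\ell^nT_X$. As $\Isom_K(X,Y)$ is finite, one isomorphism $f$ occurs for infinitely many $n$. It agrees with $\phi$ on $V$.

It remains to see that $f_\ast^{-1}\phi$ is inner. Its logarithm is a derivation of $\fu_X$ that raises the lower central filtration, and its class modulo inner derivations is fixed by $G_K$. An element of $G_K$ that acts on $V$ as a scalar $\lambda$ of infinite order acts on the graded quotients of the space of such classes as $\lambda^j$, with $j\ge1$. So the class is zero. \qed

\medskip

Corollary~\ref{cor:centralizer} is the case $X=Y$. For its last assertion, note that an automorphism of $X$ that acts as $-1$ on $V$ is an involution whose quotient has genus $0$, and that a hyperelliptic involution, being unique, is defined over $K$.

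\section{Affine Curves}
\label{sec:affine}

In this section we prove Theorem~\ref{thm:affine}. Let $\phi:\U_X\to\U_Y$ be equivariant. Denote the logarithm of a generator of an inertia group at a puncture $x$ by $z_x$. These elements generate the kernel $\fk_X$ of $\fu_X\to\fu_\Xbar$ as a closed ideal. If $x$ is rational, a tangential base point at $x$ lifts $\rho_X$ to an action $g\mapsto g_x$ of $G_K$ on $\U_X$ for which $g_x(z_x)=\kappa(g)z_x$, where $\kappa$ is the cyclotomic character.

\begin{lemma}
We have $\phi(\fk_X)=\fk_Y$.
\end{lemma}

\begin{proof}
We may enlarge $K$ so that all punctures are rational and $\Ybar$ has a rational point. This point gives an action of $G=G_K$ on $\Delta_\Ybar$ that satisfies (H). Let $\psi$ be the composite $\U_X\to\U_Y\to\U_\Ybar$, and fix a puncture $x$ of $X$. Then
$$
\psi\circ g_x=\Ad(u_g)\circ g\circ\psi
$$
with $u_g\in\U_\Ybar$. As $\psi$ is surjective, $\ubar_g$ is again a continuous cocycle. After enlarging $K$ once more, it takes values in $T_\Ybar$.

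Suppose that $z=\psi(z_x)$ is non-zero. An element that acts on $V_\Ybar$ as $\lambda$ has cyclotomic character $\lambda^2$. So $z$ has trivial image in $V_\Ybar$, and $\kappa$ is trivial on $G_\infty$. Let $k\ge1$ be maximal with $e^z\in\U_\Ybar^{(k)}$. The class of $z$ is a non-zero element of $\widehat P_k$ that is fixed by $[\ubar_g]\,g$ for all $g\in G_\infty$. With this action, $P_k=p_1^\ast M\otimes\cF$, where $\cF$ is pure of weight $k-1$ at the torsion points outside $Z_2\cup\dots\cup Z_k$. This contradicts Proposition~\ref{prop:no_invariants} with $D=\X^k$. So $\phi(\fk_X)\subseteq\fk_Y$, and equality follows by symmetry.
\end{proof}

Thus $\phi$ descends to an equivariant isomorphism $\U_\Xbar\to\U_\Ybar$. By Theorem~\ref{thm:main}, its outer class comes from a unique $K$-isomorphism $f:\Xbar\to\Ybar$. Identify the two compactifications by $f$, and conjugate $\phi$ so that it induces the identity of $\U_\Xbar$.

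To compare the punctures, we may assume that they are rational. Let $\widehat A$ be the completed group algebra of $\Xbar$. The higher homology of $\Xbar$ with coefficients in $\widehat A$ vanishes; cf.\ \cite{labute}. So the Gysin sequence shows that $\fk_Y^{\mathrm{ab}}=H_1(Y;\widehat A)$ is the free $\widehat A$-module on the $z_y$, and likewise for $X$.

Let $y$ be a puncture of $Y$. Since $\phi$ induces an isomorphism of these free modules, there is a puncture $x$ of $X$ for which the coefficient $a\in\widehat A$ of $z_y$ in $\phi(z_x)$ is a unit. The actions $\phi g_x\phi^{-1}$ and $g_y$ both lift $\rho_Y$, so that
$$
\phi g_x\phi^{-1}=\Ad(c_g)\,g_y
$$
for some $c_g\in\U_Y$. On $\U_\Xbar$ this reads $g_x=\Ad(c_g)g_y$. So $\bar c_g$ represents, up to sign, the Kummer class of $x-y$ in $H^1(G_K,V_\Xbar)$. The action $\phi g_x\phi^{-1}$ preserves each summand of $\fk_Y^{\mathrm{ab}}$ and multiplies $\phi(z_x)$ by $\kappa(g)$. Comparing coefficients of $z_y$ gives $g_x(a)c_g=a$. Reducing modulo the square of the augmentation ideal shows that $\bar c_g$ is a coboundary.

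The group of $K$-points of the jacobian is finitely generated, by the Lang--N\'eron theorem. So the vanishing of the Kummer class implies that $x-y$ is torsion. By Raynaud's theorem \cite{raynaud}, for each $x$ there are only finitely many $y\in\Xbar(\overline K)$ with this property. This completes the proof of Theorem~\ref{thm:affine}. \qed

\begin{thebibliography}{99}

\bibitem{blls}
D.~Bisogno, W.~Li, D.~Litt, P.~Srinivasan:
{\em Group-theoretic Johnson classes and a non-hyperelliptic curve with torsion Ceresa class}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

\bibitem{bogomolov}
F.~Bogomolov:
{\em Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C.~R. Acad. Sci. Paris 290 (1980), 701--703.

\bibitem{deligne}
P.~Deligne:
{\em Le groupe fondamental de la droite projective moins trois points}, in Galois groups over $\Q$, Springer, 1989, 79--297.

\bibitem{esnault-kerz}
H.~Esnault, M.~Kerz:
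{\em \'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021).

\bibitem{gabber-loeser}
O.~Gabber, F.~Loeser:
{\em Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996), 501--606.

\bibitem{hain:geom}
R.~Hain:
{\em The geometry of the mixed Hodge structure on the fundamental group}, in Algebraic geometry, Bowdoin, 1985, Proc. Sympos. Pure Math. 46, 1987, 247--282.

\bibitem{hain:turaev}
R.~Hain:
{\em Hodge theory of the Turaev cobracket and the Kashiwara--Vergne problem}, arXiv:1807.09209.

\bibitem{hain-matsumoto}
R.~Hain, M.~Matsumoto:
{\em Galois actions on fundamental groups of curves and the cycle $C-C^-$}, J. Inst. Math. Jussieu 4 (2005), 363--403.

\bibitem{ihara}
Y.~Ihara:
{\em On Galois representations arising from towers of coverings of $\P^1\setminus\{0,1,\infty\}$}, Invent. Math. 86 (1986), 427--459.

\bibitem{labute}
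J.~Labute:
{\em On the descending central series of groups with a single defining relation}, J. Algebra 14 (1970), 16--23.

\bibitem{litt}
D.~Litt:
{\em Arithmetic representations of fundamental groups I}, Invent. Math. 214 (2018), 605--639.

\bibitem{mochizuki}
S.~Mochizuki:
{\em The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem{nakamura-tsunogai}
H.~Nakamura, H.~Tsunogai:
{\em Some finiteness theorems on Galois centralizers in pro-$l$ mapping class groups}, J. Reine Angew. Math. 441 (1993), 115--144.

\bibitem{openai}
OpenAI:
{\em The Deligne--Drinfeld conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{raynaud}
M.~Raynaud:
{\em Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983), 207--233.

\bibitem{tamagawa}
A.~Tamagawa:
{\em The Grothendieck conjecture for affine curves}, Compositio Math. 109 (1997), 135--194.

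\bibitem{willwacher}
T.~Willwacher:
{\em The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.

\end{thebibliography}

\end{document}
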